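\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,width=170mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pt}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\numberwithin{equation}{section}

\begin{document}

\title[Unconditional uniqueness for the periodic NLS]
{Unconditional uniqueness for the periodic nonlinear Schr\"odinger equation in the full range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
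We prove that the nonlinear Schr\"odinger equation (NLS) with nonlinearity $\mu|u|^{2k}u$ on a rectangular torus $\T^d$ has at most one solution in $C_tH^s_x$ with given data, whenever $s$ is at least the scaling exponent and $H^s\subset L^{2k+1}$. This settles a conjecture of Kishimoto, endpoints included, for all $d$ and $k$ and on both rational and irrational tori. At critical regularity we show that continuity in time can be dropped exactly when no solution blows up with bounded critical norm. We deduce uniqueness in $L^\infty_tH^{1/2}_x(\T^3)$ for the defocusing cubic NLS. For the focusing cubic NLS on $\T^3$, uniqueness fails in $C_tB^{1/2}_{2,q}$ for every $q>2$, so $H^{1/2}$ is the exact threshold in this scale.
\end{abstract}

\maketitle

\section{Introduction}
Consider the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\pt_t+\Delta)u=F(u):=\mu|u|^{2k}u,\qquad \mu\in\C,
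\end{equation}
on $\T^d=\R^d/\Lambda$, where $d,k\ge1$ are integers and $\Lambda=\ell_1\Z\times\dots\times\ell_d\Z$ has arbitrary periods $\ell_j>0$. Put
\[
m=2k+1,\qquad s_c=\frac d2-\frac1k,\qquad s_e=\frac d2-\frac dm,\qquad s_*=\max\{s_c,s_e\}.
\]
Here $s_c$ is the scaling exponent, and $s\ge s_e$ is the condition $H^s\subset L^m$ under which $F(u)$ is defined. We have $s_*=s_e>s_c$ if $d\le2$, and $s_*=s_c$ if $d\ge3$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $s\ge s_*$, let $I$ be an interval, and let $u,v\in C(I;H^s(\T^d))$ be distributional solutions of \eqref{nls} that agree at one time $t_0\in I$. Then $u=v$ on $I$. If in addition $s>s_c$, the same holds for $u,v\in L^\infty_{\rm loc}(I;H^s(\T^d))$.
\end{theorem}

The second result determines when continuity can also be dropped at $s=s_c$.

\begin{theorem}\label{thm2}
Let $d\ge3$. The following statements about \eqref{nls} are equivalent.
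\begin{itemize}
\item[(a)] Two solutions in $L^\infty_{\rm loc}(I;H^{s_c})$ that agree at one time agree on $I$.
\item[(b)] Every solution in $L^\infty_{\rm loc}(I;H^{s_c})$ belongs to $C(I;H^{s_c})$.
\item[(c)] Every bounded solution in $C((a,b);H^{s_c})$, with $a,b$ finite, extends continuously to $[a,b]$.
\end{itemize}
All three hold for the defocusing cubic NLS on $\T^3$, that is, for $(d,k,\mu)=(3,1,1)$.
\end{theorem}

The third result shows that $H^{1/2}(\T^3)=B^{1/2}_{2,2}(\T^3)$ cannot be enlarged even in the second Besov index.

\begin{theorem}\label{thm3}
The focusing cubic NLS on $\T^3$, that is, $(d,k,\mu)=(3,1,-1)$, has two different distributional solutions with the same initial datum that lie in $C([0,1];B^{1/2}_{2,q})$ for every $q>2$. In particular, they lie in $C([0,1];L^3\cap H^s)$ for every $s<1/2$.
\end{theorem}

\begin{remark}
For this equation, uniqueness in $C_tB^{1/2}_{2,q}$ therefore holds if and only if $q\le2$. We do not decide whether (a)--(c) hold for the focusing cubic NLS on $\T^3$, nor whether Theorem \ref{thm3} has a defocusing counterpart.
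\end{remark}

\subsection{Historical background}
Solutions of the NLS at low regularity are constructed with the help of auxiliary space-time norms. Kato \cite{Kato} asked when these norms can be omitted from the uniqueness statement. On $\R^d$ his results were extended by Furioli and Terraneo \cite{FT}, among others, and the cubic endpoint $\dot H^{1/2}(\R^3)$ was reached by Luo and Zheng \cite{LZR}.

On the circle, Guo, Kwon and Oh \cite{GKO} treated the cubic NLS for $s\ge1/6$ by normal form reductions. Peng \cite{Peng} showed that this exponent is sharp within a class of singular solutions. Kishimoto \cite{Kish} stated the range $s\ge s_*$ as a conjecture for all $d$ and $k$, and asked about irrational tori. On rational tori he proved uniqueness for $s>s_c$, $s\ge s_e$ when $k\ge2$ or $d\ge4$. For the cubic NLS he obtained $s>2/5$ on $\T^2$ and $s>7/10$ on $\T^3$.

A second line of work uses the Gross--Pitaevskii hierarchy. Herr and Sohinger \cite{HS} treated the cubic NLS on all rectangular tori, for $s>7/12$ if $d=2$, for $s>4/5$ if $d=3$, and for $s>s_c$ if $d\ge4$. Chen and Holmer \cite{CH19,CH22} and Chen, Shen and Zhang \cite{CSZ} reached $s=s_c$ for the cubic and quintic equations with $s_c\ge1$.

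The two works closest to this paper are more recent. Luo and Zheng \cite{LZ} proved Theorem \ref{thm1} for the cubic NLS with $\mu=\pm1$ in $C_tH^{1/2}_x$ on the standard torus $\T^3$. Chen, Holmer and Shen \cite{CHS} proved uniqueness in $L^\infty_tH^1_x$ for the defocusing energy-critical NLS on $\T^3$ and $\T^4$, using conservation of energy.

To our knowledge, the following cases of Theorem \ref{thm1} are new: the cubic NLS on $\T^2$ for $1/3\le s\le2/5$, even on the square torus; the critical case for $d\ge3$ and $k\ge3$; and, on irrational tori, the endpoint $s=s_*$ for $d=2$ and for $(d,k)=(3,1)$. Theorems \ref{thm2} and \ref{thm3} strengthen the result of \cite{LZ} and show that it is optimal.

\subsection{The difficulty below the energy space}
Both \cite{LZ} and \cite{CHS} compare an arbitrary solution with the strong flow through a stability estimate in a negative Sobolev space $H^{-\sigma}$. We do the same. Proposition \ref{prop2} below is the $H^{-1}$ stability lemma of \cite{CHS} for general $d$, $k$ and $\sigma$, an extension anticipated in a remark there. The telescoping argument that goes with it is classical, compare \cite{Bressan}.

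If $s_c\ge1$, then $F$ maps $H^{s_c}$ continuously into $H^{-s_c}$, and nothing more is needed. The difficulty lies in the cases $d\le2$ and $(d,k)=(3,1)$. There Sobolev's embedding gives only $F(u)\in L^\infty_tL^1_x$, while the comparison needs $F(u)\in L^1_tH^{-\sigma}_x$. The missing integrability has to come from the equation. That it can do so on $\T^3$ is the main idea of \cite{LZ}.

\subsection{Strategy for proving the main results}
As in \cite{BGT,KT}, we approximate $P_Nu$ by a free wave on each time interval of length $O(1/N)$. For $d\le2$ the remainder is controlled by the $L^1_x$ norm of $F(u)$ alone. For $(d,k)=(3,1)$ we bound it, at each time, by a maximal function of $\|P_NF(u)\|_{L^1_x}$. A frequency envelope argument then replaces the two contractions and the Lorentz space estimates of \cite{LZ}.

The equivalence in Theorem \ref{thm2} comes from Baire's theorem on the set of singular times, and needs no conservation law. For the defocusing cubic NLS on $\T^3$, Song and Zhang \cite{SZ} showed that a solution bounded in $H^{1/2}$ on its whole lifespan is global. We need this at each endpoint separately, so we derive (c) from the theorem of Kenig and Merle \cite{KM}. That derivation follows the scheme of Ionescu and Pausader \cite{IP}, and uses weak limits in the spirit of Kwak \cite{Kwak}.

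Theorem \ref{thm3} rests on a standing wave with a singularity of size $|x|^{-1}|\log|x||^{-1/2}$, the behavior found by Aviles \cite{Aviles}. The idea of using singular stationary states against uniqueness comes from work on the heat equation by Ni and Sacks \cite{NS} and Terraneo \cite{Ter}.

\subsubsection*{Outline of the paper}
Section \ref{sec2} derives Theorem \ref{thm1} from Propositions \ref{prop1} and \ref{prop2}, which are proved in Sections \ref{sec3} and \ref{sec4}. Sections \ref{sec5} and \ref{sec6} contain the proofs of Theorems \ref{thm2} and \ref{thm3}.

\subsection{Notation}
Implicit constants may depend on $d,k,\mu,\Lambda$ and on fixed exponents. The letters $K,L,M,N$ denote dyadic numbers $\ge1$. The multiplier $P_{\le N}$ has symbol $\varphi(\xi/N)$, where $0\le\varphi\le1$ is smooth and radial, equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. We put $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$, $P_{>N}=1-P_{\le N}$ and $u_N=P_Nu$. The norm of $B^{1/2}_{2,q}$ is the $\ell^q$ norm of $(N^{1/2}\|f_N\|_{L^2})_N$. For a set $\cC$, $P_\cC$ is the sharp Fourier projection onto $\cC$.

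The class $L^\infty_{\rm loc}(I)$ refers to all compact subintervals of $I$. A solution in $L^\infty_{\rm loc}(I;H^s)$ with $s\ge s_e$ has $F(u)\in L^\infty_{\rm loc}L^1_x$, so its Fourier coefficients are locally Lipschitz in time. We always take this representative. It is weakly continuous in $H^s$, continuous in $H^{s'}$ for $s'<s$, and satisfies
\[
u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\,\cI F(u)(t),\qquad \cI G(t):=\int_{t_0}^te^{i(t-\tau)\Delta}G(\tau)\,d\tau .
\]

Below, $J$ is a compact interval with $|J|\le1$. For a right-continuous $y:J\to\C$ let $\|y\|_{V^2}^2=\sup_J|y|^2+\sup\sum_j|y(t_j)-y(t_{j-1})|^2$, the second supremum being over increasing sequences in $J$. Following \cite{HTT}, set
\[
\|u\|_{Y^s(J)}^2=\sum_\xi\langle\xi\rangle^{2s}\big\|e^{it|\xi|^2}\widehat u(t,\xi)\big\|_{V^2}^2 .
\]
This norm controls $\sup_J\|u(t)\|_{H^s}$, equals $\|f\|_{H^s}$ for $u=e^{it\Delta}f$, and is square summable over disjoint frequency sets. An element of $Y^s$ with continuous Fourier coefficients lies in $C(J;H^s)$. Also $\|\cI G\|_{Y^s}\lesssim\|G\|_{L^1_tH^s_x}$. We use three known facts.

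\begin{itemize}
\item[(Y1)] (Duality, \cite{HTT}.) For $G\in L^1_{t,x}$ we have $\|\cI G\|_{Y^s}\lesssim\sup|\iint G\bar v|$, where $v$ has finitely many Fourier modes and $\|v\|_{Y^{-s}}\le1$.
\item[(Y2)] (\cite[Proposition 2.5]{HHK}.) Every $u\in Y^0$ is a sum $\sum_{n\ge0}u^{(n)}$, where $e^{-it\Delta}u^{(n)}$ is a step function with $O(4^n)$ steps, $\|u^{(n)}\|_{L^\infty_tL^2_x}\lesssim2^{-n}\|u\|_{Y^0}$, and $u^{(n)}$ has its frequencies among those of $u$.
\item[(Y3)] (Strichartz estimates, \cite{BD,KV}.) Let $p_*=2(d+2)/d<p\le\infty$ and $\alpha(p)=\frac d2-\frac{d+2}p$. For every cube $\cC$ of side $N$,
\[
\|P_\cC u\|_{L^p(J\times\T^d)}\lesssim N^{\alpha(p)}\|P_\cC u\|_{Y^0}.
\]
\end{itemize}
The cited papers prove (Y3) for free waves and centered cubes. The form above follows from Galilean invariance and (Y2).

\section{Proof of Theorem \ref{thm1}}\label{sec2}
The theorem follows from two propositions. The first supplies the integrability of the nonlinearity.

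\begin{proposition}\label{prop1}
There are $\eta_1>0$ and $\sigma$, with $\sigma=s_c$ if $d\ge3$ and $\max\{s_c,0\}<\sigma<s_e$ if $d\le2$, such that the following holds. Let $u\in L^\infty(J;H^{s_*})$ be a solution. If $(d,k)=(3,1)$, assume also that $\sup_J\|P_{>K}u(t)\|_{H^{1/2}}\le\eta_1$ for some $K$. Then
\[
F(P_{\le L}u)\longrightarrow F(u)\quad\text{in }L^1(J;H^{-\sigma})\quad\text{as }L\to\infty .
\]
\end{proposition}

We fix this $\sigma$. Note that $0<\sigma<d/2$ and $\sigma\ge s_c$. For $A\ge1$, $\eta>0$ and $K$, define
\begin{align*}
\cU=\cU(A,\eta,K)&=\{f:\ \|f\|_{H^\sigma}\le A,\ \|P_{>K}f\|_{H^\sigma}\le\eta\},\\
\cB(J)&=\{v\in C(J;H^\sigma):\ \|v\|_{Y^\sigma(J)}\le2A,\ \|P_{>K}v\|_{Y^\sigma(J)}\le2\eta\}.
\end{align*}
Both sets are invariant under $P_{\le L}$, and $\cB$ is preserved by restriction to subintervals.

\begin{proposition}\label{prop2}
For every $A\ge1$ there is $0<\eta_0(A)\le\min\{1,\eta_1\}$ with the following property. For $0<\eta\le\eta_0(A)$ and any $K$ there is $h=h(A,\eta,K)\in(0,1]$ such that, whenever $t_0\in J$ and $|J|\le h$:
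\begin{itemize}
\item[(i)] for every $f\in\cU$ there is a solution $v\in\cB(J)$ of \eqref{nls} with $v(t_0)=f$;
\item[(ii)] if $v,w\in\cB(J)$, $v$ solves \eqref{nls} and $(i\pt_t+\Delta)w=F(w)+e$, then
\begin{equation}\label{stab}
\sup_J\|v(t)-w(t)\|_{H^{-\sigma}}\le2\|v(t_0)-w(t_0)\|_{H^{-\sigma}}+C\|e\|_{L^1(J;H^{-\sigma})}.
\end{equation}
\end{itemize}
\end{proposition}

Together they give a criterion that does not assume continuity in time.

\begin{lemma}\label{ident}
Let $\eta\le\eta_0(A)$ and $|J|\le h(A,\eta,K)$. If $u\in L^\infty(J;H^{s_*})$ is a solution and $u(t)\in\cU$ for all $t\in J$, then $u\in\cB(J)$.
\end{lemma}

\begin{proof}
Let $t_0=\min J$, and let $v\in\cB(J)$ be the solution with $v(t_0)=u(t_0)$. Fix $t\in J$ with $t>t_0$. The function $w=P_{\le L}u$ takes values in $\cU$ and satisfies
\[
(i\pt_t+\Delta)w=F(w)+e_L,\qquad e_L=F(u)-F(P_{\le L}u)-P_{>L}F(u).
\]
By Proposition \ref{prop1}, $e_L\to0$ in $L^1(J;H^{-\sigma})$.

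Since $P_{\le L}F(u)\in L^\infty_tH^\sigma_x$, we can choose $t_0<t_1<\dots<t_n=t$, depending on $L$, so that the Duhamel term of $w$ has $Y^\sigma$ norm at most $\eta$ on each $J_j=[t_j,t_{j+1}]$. Then $w\in\cB(J_j)$. Let $v_j\in\cB([t_j,t])$ be the solution with $v_j(t_j)=w(t_j)$. Applying \eqref{stab} first on $[t_{j+1},t]$ and then on $J_j$ gives
\[
\|v_{j+1}(t)-v_j(t)\|_{H^{-\sigma}}\le2\|w(t_{j+1})-v_j(t_{j+1})\|_{H^{-\sigma}}\lesssim\|e_L\|_{L^1(J_j;H^{-\sigma})}.
\]
We sum over $j$, note that $v_n(t)=w(t)$, and compare $v_0$ with $v$ by \eqref{stab}. This yields
\[
\|P_{\le L}u(t)-v(t)\|_{H^{-\sigma}}\lesssim\|e_L\|_{L^1(J;H^{-\sigma})}+\|P_{>L}u(t_0)\|_{H^{-\sigma}},
\]
with a constant independent of $L$ and $n$. Letting $L\to\infty$ gives $u(t)=v(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $I$ is compact. Under either hypothesis, $u$ and $v$ lie in $L^\infty(I;H^{s_*})\cap C(I;H^\sigma)$. Their ranges are compact in $H^\sigma$, and so lie in $\cU(A,\eta_0(A),K)$ for some $A$ and $K$. By Lemma \ref{ident}, $u,v\in\cB(J)$ for every $J\subset I$ of length at most $h$. By \eqref{stab}, they agree on such a $J$ once they agree at one point of it. Finitely many overlapping intervals of this kind cover $I$.
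\end{proof}

\section{Proof of Proposition \ref{prop1}}\label{sec3}
For each $N$, cut $J$ into $N$ intervals $J_{N,j}$ of equal length. Let $t_{N,j}$ minimize $\|u_N(t)\|_{L^2}$ on the closure of $J_{N,j}$. For $t\in J_{N,j}$ write $u_N=u_N^\flat+u_N^\sharp$, where
\[
u_N^\flat(t)=e^{i(t-t_{N,j})\Delta}u_N(t_{N,j}),\qquad
u_N^\sharp(t)=-i\int_{t_{N,j}}^te^{i(t-\tau)\Delta}P_NF(u(\tau))\,d\tau .
\]
Put $\rho(r)=\frac d2-\frac dr$ and $g_N(t)=1_J(t)\|P_NF(u(t))\|_{L^1}$. Let $\cM_2g=(\cM(g^2))^{1/2}$, where $\cM$ is the Hardy--Littlewood maximal operator in time. We need three lemmas.

\begin{lemma}[Free part]\label{free}
If $2\le q<\infty$, $2\le r\le\infty$ and $2/q<\rho(r)$, then
\[
\|u_N^\flat\|_{L^q(J;L^r)}\lesssim_JN^{\rho(r)-1/q}\|u_N\|_{L^q(J;L^2)}.
\]
\end{lemma}

\begin{lemma}[Duhamel part]\label{duh}
If $d\le2$, then $\|u_N^\sharp(t)\|_{L^\infty}\lesssim\log(2N)\|F(u)\|_{L^\infty_tL^1_x}$. If $d=3$ and $4<r\le\infty$, then
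\[
\|u_N^\sharp(t)\|_{L^r}\lesssim N^{1-3/r}\cM_2g_N(t).
\]
The constants do not depend on $J$.
\end{lemma}

\begin{lemma}[Product estimate]\label{prod}
Let $(d,k)=(3,1)$, $\|f\|_{H^{1/2}}\le A$ and $\|P_{>K}f\|_{H^{1/2}}\le\eta$. For $1\le D\le\infty$ put $\omega_N=\min\{N,D\}^{1/3}$, and suppose that $\Theta=\sup_N\omega_NN^{-2/5}\|f_N\|_{L^5}$ is finite. Then there are $a_M\ge0$ with $\sum_Ma_M\lesssim\eta^2$ such that
\[
\|P_NF(f)\|_{L^1}\le C_{A,K}N^{-1/2}+C\,\Theta\sum_{M\ge N/12}\frac{a_M}{\omega_M}.
\]
The constants do not depend on $D$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop1}]
\emph{Case 1: $d\ge3$ and $(d,k)\ne(3,1)$.} Here $kd\ge m+1$, so $H^{s_c}\subset L^{kd}\subset L^{m+1}$. By duality $L^{(m+1)/m}\subset H^{-s_c}$. Hence $F:H^{s_c}\to H^{-s_c}$ is continuous and bounded on bounded sets, and dominated convergence applies.

\emph{Case 2: $d\le2$.} Let $r_0=m^2/(m-1)$, so that $\rho(r_0)=s_e+d/m^2$. Since $m\ge3$, we have $d<m$ and $d/m^2<s_e$. We can therefore choose $q$ with
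\[
\frac d{m^2}<\frac1q<\min\Big\{\frac1m,\frac{\rho(r_0)}2\Big\}.
\]
Fix $r\in(r_0,2m)$ so close to $r_0$ that $\rho(r)-1/q<s_e$ and $\sigma:=d(m/r-1/2)>\max\{s_c,0\}$. This is possible because $\sigma$ increases to $s_e$ as $r$ decreases to $r_0$.

By Lemma \ref{free}, $\|u_N^\flat\|_{L^q_tL^r_x}\lesssim_{u,J}N^{\rho(r)-1/q-s_e}$. Interpolating Lemma \ref{duh} with $\|u_N^\sharp(t)\|_{L^2}\lesssim_uN^{-s_e}$ gives $\|u_N^\sharp\|_{L^\infty_tL^r_x}\lesssim_uN^{-2s_e/r}\log(2N)$. Both bounds are summable in $N$, and $q>m$. Thus $P_{\le L}u\to u$ in $L^m_tL^r_x$, and $F(P_{\le L}u)\to F(u)$ in $L^1_tL^{r/m}_x$. Finally, $L^{r/m}\subset H^{-\sigma}$ by Sobolev's embedding.

\emph{Case 3: $(d,k)=(3,1)$.} Let $A=\sup_J\|u(t)\|_{H^{1/2}}$ and $c_N(t)=N^{1/2}\|u_N(t)\|_{L^2}$. Since $\ell^2\subset\ell^3$, we have $\sum_N\|c_N\|_{L^3(J)}^3\lesssim A^3$. Lemma \ref{free} with $q=3$ gives
\begin{equation}\label{flat3}
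\|u_N^\flat\|_{L^3_tL^r_x}\lesssim_JN^{2/3-3/r}\|c_N\|_{L^3(J)},\qquad r>4 .
\end{equation}
Let $\Theta_D(t)$ be the quantity $\Theta$ of Lemma \ref{prod} for $f=u(t)$. If $D<\infty$, Bernstein's inequality gives the \emph{a priori} bound $\Theta_D(t)\lesssim D^{1/3}A$. Lemma \ref{duh} with $r=5$ and Lemma \ref{prod} show that
\begin{align*}
\Theta_D(t)&\le\sup_NN^{-1/15}\|u_N^\flat(t)\|_{L^5}+C\cM_2\big(\sup_N\omega_Ng_N\big)(t),\\
\sup_N\omega_Ng_N(t)&\le C_{A,K}+C\eta_1^2\,\Theta_D(t).
\end{align*}
The operator $\cM_2$ is bounded on $L^3(\R)$. Using \eqref{flat3} with $r=5$, we obtain
\[
\|\Theta_D\|_{L^3(J)}\le C_{A,K,J}+C\eta_1^2\|\Theta_D\|_{L^3(J)},
\]
where $C$ depends only on $\mu$ and $\Lambda$. Choose $\eta_1$ with $C\eta_1^2\le1/2$. The last term is finite and can be absorbed. Monotone convergence as $D\to\infty$ then gives $\Theta_\infty\in L^3(J)$.

Lemma \ref{prod} with $D=\infty$ now yields $\sum_NN^{1/3}g_N\le C_{A,K}+C\Theta_\infty\in L^3(J)$. Hence the sequence $\beta_N=\|c_N\|_{L^3(J)}+N^{1/3}\|g_N\|_{L^3}$ lies in $\ell^3$. By \eqref{flat3} and Lemma \ref{duh},
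\[
\|u_N\|_{L^3_tL^r_x}\lesssim_JN^{2/3-3/r}\beta_N,\qquad r>4 .
\]
Let $M_1\ge M_2\ge M_3$. We use $r=45/11$ for $u_{M_1}$ and $r=90/19$ for the other two factors. H\"older's inequality gives
\[
\|u_{M_1}u_{M_2}u_{M_3}\|_{L^1_tL^{3/2}_x}\lesssim_J\Big(\frac{M_2}{M_1}\Big)^{1/30}\Big(\frac{M_3}{M_1}\Big)^{1/30}\beta_{M_1}\beta_{M_2}\beta_{M_3}.
\]
By the inequalities of Young and H\"older, the sum of the right side is $O(\|\beta\|_{\ell^3}^3)$. So the Littlewood--Paley expansion of $F(u)$ converges absolutely in $L^1_tL^{3/2}_x\subset L^1_tH^{-1/2}_x$. Its partial sum over frequencies at most $L$ is $F(P_{\le L}u)$, and the claim follows.
\end{proof}

It remains to prove the three lemmas.

\subsection{The free part}
For $\zeta\in C_c^\infty(\R^d)$ and $0<|t|\le1$ we claim that
\begin{equation}\label{kernel}
\Big|\sum_\xi\zeta(\xi/N)e^{ix\cdot\xi-it|\xi|^2}\Big|\lesssim_\zeta\min\big\{N^d,\ |t|^{-d/2}(1+N|t|)^d\big\}.
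\end{equation}
The first bound is trivial. By Poisson summation, the sum is a constant times the $\Lambda$-periodization of the corresponding Euclidean kernel. That kernel is $O(|t|^{-d/2})$ everywhere. At points $|y|\ge C_\zeta(1+N|t|)$ it is $O(N^d(N|y|)^{-d-1})$, by integration by parts. Summing over $y\in x+\Lambda$ proves \eqref{kernel}.

\begin{proof}[Proof of Lemma \ref{free}]
Write $\rho=\rho(r)$. For $|t|\le1/N$, interpolation of \eqref{kernel} with the $L^2$ bound gives $\|e^{it\Delta}P_{\le2N}^2\|_{L^{r'}\to L^r}\lesssim\min\{N^2,|t|^{-1}\}^{\rho}$. As $\rho q/2>1$, this function of $t$ has $L^{q/2}$ norm $O(N^{2\rho-4/q})$. Young's inequality and the $TT^*$ argument give the short-time estimate of \cite{BGT} in the form
\begin{equation}\label{short}
\|e^{it\Delta}P_{\le2N}f\|_{L^q(J';L^r)}\lesssim N^{\rho-2/q}\|f\|_{L^2},\qquad|J'|\le1/N .
\end{equation}
Apply this on each $J_{N,j}$. By the choice of $t_{N,j}$ we have $\sum_j\|u_N(t_{N,j})\|_{L^2}^q\le N|J|^{-1}\|u_N\|_{L^q(J;L^2)}^q$, and the lemma follows.
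\end{proof}

\subsection{The Duhamel part}
\begin{proof}[Proof of Lemma \ref{duh}]
In the integral defining $u_N^\sharp$ we have $|t-\tau|\le1/N$. For $d\le2$ the claim follows from \eqref{kernel} and $\int_0^{1/N}\min\{N^d,\tau^{-d/2}\}\,d\tau\lesssim\log(2N)$.

Let $d=3$. Split the integral into pieces $I_T$, where $T=2^jN^{-2}$ and $j\ge0$. The first piece is over $|t-\tau|\le N^{-2}$, and the others are over $T/2<|t-\tau|\le T$. By \eqref{kernel}, and by the dual of \eqref{short} with $(q,r)=(2,\infty)$,
\begin{align*}
\|I_T\|_{L^\infty}&\lesssim T^{-3/2}\int_{|t-\tau|\le T}g_N\lesssim T^{-1/2}\cM_2g_N(t),\\
\|I_T\|_{L^2}&\lesssim N^{1/2}\Big(\int_{|t-\tau|\le T}g_N^2\Big)^{1/2}\lesssim(NT)^{1/2}\cM_2g_N(t).
\end{align*}
Hence $\|I_T\|_{L^r}\lesssim N^{1/r}T^{2/r-1/2}\cM_2g_N(t)$. For $r>4$ the sum over $T$ is controlled by its first term, which is $N^{1-3/r}\cM_2g_N(t)$.
\end{proof}

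\subsection{The product estimate}
\begin{proof}[Proof of Lemma \ref{prod}]
Expand $F(f)$ dyadically, which is allowed because $f\in L^3$, and order the frequencies as $M_1\ge M_2\ge M_3$. Only terms with $M_1\ge N/12$ contribute to $P_NF(f)$. In the terms with $M_2<4K$ we put the highest factor in $L^2$ and the others in $L^4$. Their sum is at most $C_{A,K}N^{-1/2}$.

For the other terms we use $L^2\times L^{10/3}\times L^5$. Let $c_M=M^{1/2}\|f_M\|_{L^2}$. We have $\omega_M/\omega_{M'}\le(M/M')^{1/3}$ for $M'\le M$, and $1/3<2/5$. Therefore
\[
\|f_{M_2}\|_{L^{10/3}}\lesssim M_2^{1/10}c_{M_2},\qquad\sum_{M_3\le M_2}\|f_{M_3}\|_{L^5}\lesssim\frac{\Theta M_2^{2/5}}{\omega_{M_2}}.
\]
After summation in $M_3$, the terms with given $M_1$ and $M_2$ contribute at most a constant times
\[
\Theta\Big(\frac{M_2}{M_1}\Big)^{1/2}\frac{c_{M_1}c_{M_2}}{\omega_{M_2}}\le\frac{\Theta}{\omega_{M_1}}\Big(\frac{M_2}{M_1}\Big)^{1/6}c_{M_1}c_{M_2}.
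\]
Set $a_M=c_M\sum_{4K\le M'\le M}(M'/M)^{1/6}c_{M'}$. Schur's test gives $\sum_Ma_M\lesssim\sum_{M\ge4K}c_M^2\lesssim\eta^2$.
\end{proof}

\section{Proof of Proposition \ref{prop2}}\label{sec4}
We start with a multilinear estimate of the type used in \cite{HTT,KV}. Here $\tilde u$ stands for either $u$ or $\bar u$.

\begin{lemma}\label{multi}
If $u_1,\dots,u_m\in Y^\sigma(J)$, their product is in $L^1_{t,x}$, and for either choice of sign
\[
\|\cI(\tilde u_1\cdots\tilde u_m)\|_{Y^{\pm\sigma}}\lesssim\|u_1\|_{Y^{\pm\sigma}}\prod_{j=2}^m\|u_j\|_{Y^\sigma}.
\]
\end{lemma}

\begin{proof}
The function $\alpha$ increases from $0$ to $d/2$ on $(p_*,\infty]$. We have $\alpha(m)\le s_c$, with equality only for $d=k=1$, so $\alpha(m)<\sigma$ in all cases. By (Y3) with a suitable exponent $\ge m$, we get $\sum_N\|P_Nu_j\|_{L^m_{t,x}}<\infty$. This proves the first assertion and justifies the dyadic expansion below.

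By (Y1), it suffices to bound $\iint\tilde u_0\cdots\tilde u_m$ by the product of the norms, with one function measured in $Y^{-\sigma}$ and all others in $Y^\sigma$. Let $b_j(N)$ be the corresponding norm of $P_Nu_j$. For small $\theta>0$, define $p,r\in(p_*,\infty)$ by
\[
\alpha(r)=\sigma+\theta,\qquad3\alpha(p)=\sigma-(m-2)\theta .
\]
Then $(d+2)\big(\frac3p+\frac{m-2}r\big)=(k+1)d-2k\sigma\le d+2$, because $\sigma\ge s_c$.

Expand dyadically and relabel so that $N_0\ge\dots\ge N_m$. Only terms with $N_0\sim N_1$ contribute. Split the two highest factors into cubes of side $N_2$. Each cube of the first interacts with $O(1)$ cubes of the second. Put the three highest factors in $L^p$ and the others in $L^r$. By (Y3) and the Cauchy--Schwarz inequality over the cubes, the term is at most a constant times
\[
N_2^{3\alpha(p)}\prod_{j\ge3}N_j^{\sigma+\theta}\prod_{j\ge0}\|P_{N_j}u_j\|_{Y^0}\lesssim\frac{N_{j_*}^{2\sigma}}{(N_0N_1)^\sigma}\prod_{j\ge3}\Big(\frac{N_j}{N_2}\Big)^\theta\prod_{j\ge0}b_j(N_j).
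\]
Here $j_*$ is the index of the function measured in $Y^{-\sigma}$, and the first factor on the right is $O(1)$. Sum over $N_4,\dots,N_m$ by geometric series, over $N_2$ and $N_3$ by Schur's test, and over $N_0\sim N_1$ by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $v,w\in\cB(J)$. Then $F(v)-F(w)$ is a sum of products of $v-w$, or its conjugate, with $m-1$ factors taken from $v,w,\bar v,\bar w$. Split each of these factors by $P_{\le K}+P_{>K}$. If some factor carries $P_{>K}$, use Lemma \ref{multi}. Otherwise the coefficient of $v-w$ is a trigonometric polynomial with bounds depending only on $A$ and $K$, and we estimate the product in $L^1_tH^{\pm\sigma}_x$. We obtain
\begin{equation}\label{lip}
\|\cI(F(v)-F(w))\|_{Y^{\pm\sigma}}\le(C\eta A^{m-2}+C_{A,K}h)\|v-w\|_{Y^{\pm\sigma}}\le\tfrac14\|v-w\|_{Y^{\pm\sigma}},
\end{equation}
if first $\eta_0(A)$ and then $h$ are small. With the lower sign, \eqref{lip} and Duhamel's formula give (ii).

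Taking $w=P_{\le K}v$ in \eqref{lip} gives $\|\cI F(v)\|_{Y^\sigma}\le\eta/2+C_{A,K}h\le\eta$, after $h$ is decreased. So $v\mapsto e^{i(t-t_0)\Delta}f-i\,\cI F(v)$ maps $\cB(J)$ into itself. By \eqref{lip} it is a contraction in $Y^\sigma$, which proves (i).
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec5}
The last assertion of the theorem follows from the next proposition and the symmetry $u(t)\mapsto\overline{u(-t)}$.

\begin{proposition}\label{noblow}
Let $(d,k,\mu)=(3,1,1)$ and $T\le1$. If $u\in C([0,T);H^{1/2})$ is a solution with $\|u(t)\|_{H^{1/2}}\le A$ for all $t$, then $u(t)$ converges in $H^{1/2}$ as $t\to T$.
\end{proposition}

We first prove the equivalence, and then the proposition.

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $\sigma=s_c$. Theorem \ref{thm1} shows that (b) implies (a).

Assume (a), and let $u$ be as in (c). Its Fourier coefficients are Lipschitz, so it extends to a weakly continuous solution on $[a,b]$. Near each endpoint, (a) identifies it with the continuous solution from Proposition \ref{prop2}. This proves (c).

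Assume (c). Let $u$ be a solution on a compact interval $I$ with $\|u(t)\|_{H^\sigma}\le A$, where $A\ge1$, and put $\eta=\eta_0(A)$. Let $\Sigma$ be the closed set of times having no neighborhood in $I$ on which $u$ is continuous in $H^\sigma$. Suppose that $\Sigma\ne\emptyset$. The sets
\[
\Sigma_K=\{t\in\Sigma:\ \|P_{>K}u(t)\|_{H^\sigma}\le\eta/2\}
\]
cover $\Sigma$, and they are closed because $u$ is weakly continuous. By Baire's theorem there are $K$, $t_0\in\Sigma$ and an interval $J=I\cap[t_0-\delta,t_0+\delta]$, $\delta>0$, with $\Sigma\cap J\subset\Sigma_K$. Shrink $\delta$ so that $|J|\le\min\{h(A,\eta,K),h(A,\eta/2,K)\}$.

Let $t\in J\setminus\Sigma$. Among the points of $\Sigma$ between $t_0$ and $t$, with $t_0$ included, let $a$ be the closest to $t$. By (c) and weak continuity, $u$ is continuous on the closed interval with endpoints $a$ and $t$. By Theorem \ref{thm1}, it agrees there with the solution of Proposition \ref{prop2} issued from $u(a)\in\cU(A,\eta/2,K)$. Hence $\|P_{>K}u(t)\|_{H^\sigma}\le\eta$.

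We have shown that $u(t)\in\cU(A,\eta,K)$ for every $t\in J$. By Lemma \ref{ident}, $u$ is continuous on $J$, contradicting $t_0\in\Sigma$. This proves (b).
\end{proof}

\subsection{Refined estimates on $\T^3$}
From now on $(d,k)=(3,1)$. Define
\[
\|v\|_Z=\sup_MM^{1/4}\|v_M\|_{L^4_{t,x}},\qquad\|v\|_W=\sup_M\|v_M\|_{Y^{1/2}},\qquad\kappa(N,M)=\Big(\frac MN+\frac1M\Big)^{1/64}.
\]
By (Y3), $M^{1/4}\|v_M\|_{L^4_{t,x}}\lesssim\|v_M\|_{Y^{1/2}}$. Also $\sum_{M\lesssim N}\kappa(N,M)\lesssim1$. The next lemma is the strip argument of \cite{HTT,HTT14}; see also \cite{SZ}.

\begin{lemma}\label{bil}
For $M\lesssim N$,
\begin{align*}
\|u_Nv_M\|_{L^2_{t,x}}&\lesssim\kappa(N,M)\|u_N\|_{Y^0}\big(\|v_M\|_{Y^{1/2}}\,M^{1/4}\|v_M\|_{L^4_{t,x}}\big)^{1/2}\\
&\lesssim\kappa(N,M)\|u_N\|_{Y^0}\|v_M\|_{Y^{1/2}}.
\end{align*}
\end{lemma}

\begin{proof}
If $M\sim N$, use H\"older's inequality and (Y3). Let $M\ll N$. By orthogonality in $x$, we may assume that $u_N$ has frequencies in a cube $\cC$ of side $M$ with center $\xi_0$, where $|\xi_0|\sim N$. H\"older's inequality and (Y3) give the bound $\|u_N\|_{Y^0}M^{1/4}\|v_M\|_{L^4_{t,x}}$. Taking geometric means, it remains to prove
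\begin{equation}\label{gain}
\|u_Nv_M\|_{L^2_{t,x}}\lesssim\theta^{1/2}M^{1/2}\|u_N\|_{Y^0}\|v_M\|_{Y^0},\qquad\theta=(M/N+1/M)^{1/16}.
\end{equation}

First let $u_N=e^{it\Delta}f$ and $v_M=e^{it\Delta}g$. Put $\nu=\max\{M^2/N,1\}$, and cut $\cC$ into the slabs
\[
R_j=\{\xi\in\cC:\ j\nu\le(\xi-\xi_0)\cdot\xi_0/|\xi_0|<(j+1)\nu\}.
\]
Each contains $O(\nu M^2)$ frequencies, so $\|P_{R_j}u_N\|_{L^\infty}\lesssim\nu^{1/2}M\|P_{R_j}f\|_{L^2}$. Interpolating with (Y3) for $p=7/2$ gives $\|P_{R_j}u_N\|_{L^4_{t,x}}\lesssim\theta M^{1/4}\|P_{R_j}f\|_{L^2}$ on every unit time interval.

Let $\vartheta(t)$ be a Schwartz function with compact Fourier support and $|\vartheta|\ge1$ on $J$. The time frequencies of $\vartheta\,(P_{R_j}u_N)\,v_M$ are within $O(N\nu)$ of $-|\xi_0|^2-2|\xi_0|j\nu$. These products are therefore almost orthogonal in $L^2(\R\times\T^3)$. Hence $\|u_Nv_M\|_{L^2_{t,x}}\lesssim\theta M^{1/2}\|f\|_{L^2}\|g\|_{L^2}$.

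In general, normalize both $Y^0$ norms to be $1$ and decompose by (Y2). Summing the estimate for free waves over all pairs of steps gives $\|u_N^{(n)}v_M^{(n')}\|_{L^2_{t,x}}\lesssim\theta M^{1/2}$. The $L^4$ estimate gives instead the bound $2^{-(n+n')/2}M^{1/2}$. Summing the smaller of the two over $n,n'$ proves \eqref{gain}.
\end{proof}

\begin{lemma}\label{tri}
With the outer sum taken over the permutations $(u,v,w)$ of the three functions $(u^1,u^2,u^3)$,
\[
\|P_N\cI(u^1\overline{u^2}u^3)\|_{Y^{1/2}}\lesssim\sum\|w\|_Z^{1/2}\|w\|_W^{1/2}\|v\|_W\sum_{M\ge N/12}\frac NM\|u_M\|_{Y^{1/2}}.
\]
\end{lemma}

\begin{proof}
By (Y1), we test against $z_N$, where $\|z\|_{Y^{-1/2}}\le1$. Consider the product of $u_{M_1}$, $v_{M_2}$ and $w_{M_3}$ with $M_1\ge M_2\ge M_3$. Only $M_1\ge N/12$ contributes. If $M_1\le100N$, apply Lemma \ref{bil} to $z_Nv_{M_2}$ and $u_{M_1}w_{M_3}$, and sum over $M_2$ and $M_3$. Otherwise $M_2\sim M_1$, and we apply it to $u_{M_1}z_N$ and $v_{M_2}w_{M_3}$. The first product is $O(NM_1^{-1/2}\|u_{M_1}\|_{Y^{1/2}})$ in $L^2$. The second, summed over $M_3$, is $O(M_1^{-1/2}\|v\|_W\|w\|_Z^{1/2}\|w\|_W^{1/2})$.
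\end{proof}

\subsection{Exclusion of bounded blow-up}
Let $S=L^8_tL^4_x$, a norm invariant under the scaling of the cubic NLS. On $\T^3$, interpolation between $L^4_{t,x}$ and $L^\infty_tL^4_x$ gives $\|u_N\|_S\lesssim\|u_N\|_{Y^{1/2}}$. By the Littlewood--Paley inequality, $\|u\|_S\lesssim\|u\|_{Y^{1/2}}$. On $\R^3$, the Strichartz, dispersive and Hardy--Littlewood--Sobolev inequalities give
\begin{equation}\label{eucl}
\|e^{it\Delta}\phi\|_S\lesssim\|\phi\|_{\dot H^{1/2}},\qquad\Big\|\int_{\tau<t}e^{i(t-\tau)\Delta}G(\tau)\,d\tau\Big\|_S\lesssim\|G\|_{L^{8/3}_tL^{4/3}_x}.
\end{equation}
In particular, solutions on $\R^3$ are unique in $L^\infty_t\dot H^{1/2}_x\cap S$.

We use the theorem of Kenig and Merle \cite{KM}: \emph{if a strong solution of the defocusing cubic NLS on $\R^3$ is bounded in $\dot H^{1/2}$ on its forward lifespan $[0,T_+)$, then $T_+=\infty$ and it scatters.} Such a solution lies in $S([0,\infty))$. Comparing with the strong solution, and separating the cases $T_+\le b$ and $T_+>b$, we get the following consequence.
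\begin{itemize}
\item[(KM)] Let $b\le\infty$. If a solution $v\in L^\infty([0,b);\dot H^{1/2}(\R^3))$ lies in $S([0,b'])$ for all $b'<b$, then $v\in S([0,b))$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{noblow}]
Suppose that $u(t)$ does not converge. Below, $c$ and $c_1,c_2$ denote positive constants that depend only on $A$ and $\Lambda$.

\emph{Step 1: points of concentration.} By Lemma \ref{ident}, $u\in Y^{1/2}(J)$ for compact $J\subset[0,T)$. Lemma \ref{tri} and Schur's test give
\[
\|u\|_{Y^{1/2}(J)}\le A+C\|u\|_{Z(J)}^{1/2}\|u\|_{Y^{1/2}(J)}^{5/2}.
\]
Both norms depend continuously on the endpoints of $J$. This follows by dominated convergence, since the Fourier coefficients are Lipschitz. Hence there is $\delta=\delta(A)>0$ such that $\|u\|_{Z(J)}\le\delta$ implies $\|u\|_{Y^{1/2}(J)}\le2A$.

If this applied to all $J\subset[a,T)$ for some $a$, then $\sum_\xi\langle\xi\rangle\sup_{[a,T)}|\widehat u(t,\xi)|^2$ would be finite and $u(t)$ would converge. So there are consecutive intervals $I_j=[a_j,a_{j+1}]\subset[0,T)$, $j\ge0$, with $\|u\|_{Z(I_j)}=\delta$ and $\|u\|_{Y^{1/2}(I_j)}\le2A$. Clearly $|I_j|\to0$.

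Choose $N_j$ with $N_j^{1/4}\|u_{N_j}\|_{L^4(I_j\times\T^3)}\ge\delta/2$. Bernstein's inequality gives $|I_j|\ge cN_j^{-2}$, so $N_j\to\infty$. Interpolation with (Y3) for $p=7/2$ gives $\|u_{N_j}\|_{L^\infty(I_j\times\T^3)}\ge cN_j$. Moreover $|\nabla u_N|\lesssim_AN^2$ and, by the equation, $|\pt_tu_N|\lesssim_AN^3$. After decreasing $c$, we find $t_j$ and $x_j$ such that $[t_j-cN_j^{-2},t_j+cN_j^{-2}]\subset I_j$ and
\begin{equation}\label{bubble}
|u_{N_j}(t,x)|\ge cN_j\quad\text{for }|t-t_j|\le cN_j^{-2},\ |x-x_j|\le cN_j^{-1}.
\end{equation}

\emph{Step 2: Euclidean limits.} By a diagonal argument, we let $n\to\infty$ along a subsequence for which all limits below exist, for all $l,l',i\ge0$. We call $l$ and $l'$ equivalent if
\begin{equation}\label{equiv}
\Big|\log\frac{N_{n+l}}{N_{n+l'}}\Big|+N_{n+l}^2|t_{n+l}-t_{n+l'}|+N_{n+l}\operatorname{dist}(x_{n+l},x_{n+l'})
\end{equation}
stays bounded. Otherwise one of the three terms tends to infinity.

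Fix $l$, write $N=N_{n+l}$, and define on $\R^3$
\[
u^l_n(t,x)=N^{-1}u(t_{n+l}+t/N^2,\ x_{n+l}+x/N),\qquad\tau_i=\lim N^2(a_{n+i}-t_{n+l})\in[-\infty,\infty].
\]
Then $\tau_l<0<\tau_{l+1}$. On any fixed ball and for large $n$, the $L^3$ norm and the Gagliardo $\dot H^{1/2}$ seminorm of $u_n^l(t)$ are $O(A)$, by scale invariance. The time derivatives are bounded in $H^{-2}_{\rm loc}$. So $u_n^l\to v^l$ in $L^2_{\rm loc}(\R^3)$, locally uniformly on $(\tau_0,\sup_i\tau_i)$.

Fatou's lemma shows that $v^l\in L^\infty_t\dot H^{1/2}_x$ and that $v^l\in S((\tau_0,\tau_i))$ for every $i$. The bounds in $S$ also give $F(u_n^l)\to F(v^l)$ in $L^1_{\rm loc}$, so $v^l$ solves the cubic NLS on $\R^3$. The $L^3$ bound is uniform over all unit balls, so these limits may be tested against Schwartz functions.

If $l'$ is equivalent to $l$, then \eqref{bubble} for $j=n+l'$ passes to the limit. Since $S$ is scale invariant, it gives
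\begin{equation}\label{lower}
\|v^l\|_{S((\tau_{l'},\tau_{l'+1}))}\ge c_1 .
\end{equation}
By (KM), this can happen for only finitely many $l'>l$. Hence there are infinitely many pairwise inequivalent indices.

\emph{Step 3: each limit is seen by the linear flow.} Let $\phi^l\in\dot H^{1/2}(\R^3)$ be the weak limit of $N^{-1}[e^{i(t_{n+l}-a_n)\Delta}u(a_n)](x_{n+l}+x/N)$. We claim that
\begin{equation}\label{limduh}
v^l(t)=e^{it\Delta}\phi^l-i\int_{\tau_0}^te^{i(t-\tau)\Delta}F(v^l(\tau))\,d\tau,\qquad\tau_0<t<\tau_{l+1}.
\end{equation}
Take $\psi$ with $\widehat\psi\in C_c^\infty(\R^3\setminus\{0\})$, put $\Psi=e^{it\Delta}\psi$, and define a free wave on $\T^3$ by
\[
\Psi_n(t,x)=N^2\sum_{\ell\in\Lambda}\Psi\big(N^2(t-t_{n+l}),\ N(x-x_{n+l}+\ell)\big).
\]
Its frequencies have size $\sim_\psi N$. By Poisson summation, $\|\Psi_n(t)\|_{\dot H^{-1/2}(\T^3)}\to\|\psi\|_{\dot H^{-1/2}(\R^3)}$. We have
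\[
\langle u(t),\Psi_n(t)\rangle=\langle u(a_n),\Psi_n(a_n)\rangle-i\int_{a_n}^t\langle F(u),\Psi_n\rangle\,d\tau,\qquad\langle u(a_n),\Psi_n(a_n)\rangle\to\langle\phi^l,\psi\rangle .
\]
After rescaling and unfolding, the integrand is bounded on bounded time intervals and the integral converges there to that of $\langle F(v^l),\Psi\rangle$. This proves \eqref{limduh} if $\tau_0$ is finite. If $\tau_0=-\infty$, we must also show that
\begin{equation}\label{far}
\lim_{R\to\infty}\limsup_{n\to\infty}\Big|\int_{J'}\langle F(u),\Psi_n\rangle\,d\tau\Big|=0,\qquad J'=[a_n,\ t_{n+l}-RN^{-2}].
\end{equation}

In proving \eqref{far}, constants may depend on $A$, $l$ and $\psi$. We have $\|u\|_{Y^{1/2}(J')}\lesssim1$ and $\|\Psi_n\|_{Y^0}\lesssim N^{1/2}$. Put $\varepsilon=R^{-3/2}+(t_{n+l}-a_n)^{3/2}$. By \eqref{kernel}, $|\Psi_n|\lesssim\varepsilon N^2$ on $J'$. Interpolation with (Y3) for $p=7/2$ then gives $\|\Psi_n\|_{L^4(J'\times\T^3)}\lesssim\varepsilon^{1/8}N^{3/4}$. Expand $F(u)$ with $M_1\ge M_2\ge M_3$, where necessarily $M_1\gtrsim N$. Fix a large $L$, and let $n$ be large.
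\begin{itemize}
\item If $M_2\le L$, put $\Psi_n$ and $u_{M_1}$ in $L^\infty_tL^2_x$ and the other factors in $L^\infty_{t,x}$. These terms sum to at most $C_L|J'|$.
\item If $L<M_2<N/L$, then $M_1\sim N$. Apply Lemma \ref{bil} to $\Psi_nu_{M_2}$ and $u_{M_1}u_{M_3}$. These terms sum to $O(L^{-1/64})$.
\item If $M_2\ge N/L$, put $\Psi_n$ and $u_{M_1}$ in $L^4_{t,x}$ and apply Lemma \ref{bil} to $u_{M_2}u_{M_3}$. Each term is $O(\varepsilon^{1/8}N^{3/4}M_1^{-1/4}M_2^{-1/2}\kappa(M_2,M_3))$, and the sum is $O(\varepsilon^{1/8}L^{1/2})$.
\end{itemize}
Letting $n$, $R$ and $L$ tend to infinity, in this order, proves \eqref{far} and hence \eqref{limduh}.

By \eqref{eucl} and \eqref{limduh}, the continuous function $y(t)=\|v^l\|_{S((\tau_0,t))}$ satisfies $y\le C\|\phi^l\|_{\dot H^{1/2}}+Cy^3$. It starts from $0$ and reaches $c_1$, by \eqref{lower} with $l'=l$. Evaluating where $y=\min\{c_1,(2C)^{-1/2}\}$ gives $\|\phi^l\|_{\dot H^{1/2}}\ge2c_2$, with $c_2$ independent of $l$.

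\emph{Step 4: orthogonality.} Take $p$ pairwise inequivalent indices. For each of them choose $\psi^l$ as above, with $\|\psi^l\|_{\dot H^{-1/2}}=1$ and $\operatorname{Re}\langle\phi^l,\psi^l\rangle\ge c_2$. We check that the functions $\Psi_n^l(a_n)$ are asymptotically orthogonal in $\dot H^{-1/2}(\T^3)$.

If the first term in \eqref{equiv} diverges, their Fourier supports are eventually disjoint. Otherwise the ratio of the two scales is eventually constant. The inner product is then $N^{-3}$ times a sum as in \eqref{kernel}, evaluated at $(t_{n+l'}-t_{n+l},x_{n+l'}-x_{n+l})$. If the second term in \eqref{equiv} diverges, this tends to $0$ by \eqref{kernel}, because $t_{n+l'}-t_{n+l}\to0$. If only the third term diverges, it tends to $0$ by Poisson summation and the rapid decay of the Euclidean kernel.

Pairing $u(a_n)$ with $\sum_l\Psi_n^l(a_n)$ and letting $n\to\infty$ gives $pc_2\le A\sqrt p$. This is false for large $p$.
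\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec6}
For a large parameter $\lambda$, put $\gamma_N=(\lambda+\log N)^{-1/2}$. Implicit constants in this section do not depend on $\lambda$. The first of the two solutions is a standing wave built from the following function.

\begin{lemma}\label{stat}
For large $\lambda$ there is a real $Q\in L^3(\T^3)\setminus L^4(\T^3)$ such that $(1-\Delta)Q=Q^3$ in the sense of distributions and $N^{1/2}\|Q_N\|_{L^2}\lesssim\gamma_N$ for all $N$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm3}]
The function $e^{it}Q$ solves the focusing cubic NLS and is not in $L^4([0,1]\times\T^3)$.

To find a second solution, consider the Banach space of functions on $[0,1]\times\T^3$ with continuous Fourier coefficients and
\[
\|u\|_*=\sup_N\gamma_N^{-1}\|u_N\|_{Y^{1/2}}<\infty .
\]
By (Y3) it embeds in $L^4_{t,x}$. We have $\|u\|_Z\lesssim\|u\|_W\le\lambda^{-1/2}\|u\|_*$, and $\gamma_M\lesssim\gamma_N$ for $M\ge N/12$. Lemma \ref{tri} therefore gives
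\[
\|\cI(u^1\overline{u^2}u^3)\|_*\lesssim\lambda^{-1}\|u^1\|_*\|u^2\|_*\|u^3\|_* .
\]
Since $\|e^{it\Delta}Q\|_*\lesssim1$, the map $u\mapsto e^{it\Delta}Q-i\,\cI F(u)$ is a contraction on a ball when $\lambda$ is large. Its fixed point $u$ is a distributional solution with $u(0)=Q$. It lies in $L^4_{t,x}$, so it differs from $e^{it}Q$.

Both solutions have continuous Fourier coefficients, and their dyadic pieces are $O(\gamma_N)$ in $H^{1/2}$, uniformly in time. As $(\gamma_N)\in\ell^q$ for every $q>2$, both are continuous in $B^{1/2}_{2,q}$. The last assertion follows from $B^{1/2}_{2,3}\subset L^3\cap H^s$ for $s<1/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stat}]
Let $\lambda>12$, and let $y$ solve
\[
y''+y'+y^3=0,\qquad y(0)=\lambda^{-1/2},\qquad y'(0)=-\tfrac32\lambda^{-3/2}.
\]
As long as $-2y^3<y'<-y^3$, we have $2<(y^{-2})'<4$, and so
\begin{equation}\label{ode}
(\lambda+4\tau)^{-1/2}\le y(\tau)\le(\lambda+2\tau)^{-1/2}.
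\end{equation}
At a first time with $y'=-y^3$ we would have $(y'+y^3)'=-3y^5<0$. At a first time with $y'=-2y^3$ we would have $(y'+2y^3)'=y^3-12y^5>0$. Both are impossible, so these bounds hold for all $\tau\ge0$.

For $0<|x|\le1$ put $U(x)=|x|^{-1}y(\log(1/|x|))$. Then $-\Delta U=U^3$ away from the origin, and $|\nabla U|\lesssim U/|x|$. By \eqref{ode}, $\int U^3\lesssim\lambda^{-1/2}$, while $U\notin L^4$ near the origin. The boundary terms in Green's formula on $|x|=r$ are $O(y(\log(1/r)))$ and tend to $0$ with $r$. Hence $-\Delta U=U^3$ also holds across the origin.

Fix a smooth cutoff $\chi$, equal to $1$ near $0$ and supported in $|x|<\min\{1,\ell_1/2,\ell_2/2,\ell_3/2\}$. Regard $U_0=\chi U$ as a function on $\T^3$. Then $\|U_0\|_{L^3}\lesssim\lambda^{-1/6}$, and
\[
f:=U_0^3-(1-\Delta)U_0=(\chi^3-\chi)U^3-\chi U+2\nabla\chi\cdot\nabla U+U\Delta\chi
\]
satisfies $\|f\|_{L^2}\lesssim\lambda^{-1/2}$. We look for $Q=U_0+w$ with
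\[
w=(1-\Delta)^{-1}\big(f+3U_0^2w+3U_0w^2+w^3\big).
\]
The operator $(1-\Delta)^{-1}$ maps $L^{6/5}$ to $H^1\subset L^6$. By H\"older's inequality, for large $\lambda$ the right side is a contraction on a ball of radius $O(\lambda^{-1/2})$ in the real space $H^1$. The resulting $Q$ solves the equation, and $Q\in L^3\setminus L^4$.

It remains to estimate the dyadic pieces. First, $N^{1/2}\|w_N\|_{L^2}\lesssim(\lambda N)^{-1/2}\le\gamma_N$. Next, \eqref{ode} and polar coordinates give
\begin{align*}
\|\chi(Nx)U_0\|_{L^2}^2&\lesssim\int_0^{1/N}y(\log\tfrac1r)^2\,dr\lesssim\frac{\gamma_N^2}N,\\
\|(1-\chi(Nx))U_0\|_{H^1}^2&\lesssim\int_0^{\log(CN)}\frac{e^\tau}{\lambda+\tau}\,d\tau\lesssim N\gamma_N^2 .
\end{align*}
Since $\|P_Ng\|_{L^2}\lesssim N^{-1}\|g\|_{H^1}$, we conclude that $N^{1/2}\|P_NU_0\|_{L^2}\lesssim\gamma_N$.
\end{proof}

\end{document}
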